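\documentclass{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\Zs}{Z^{\mathrm{str}}}
\newcommand{\Zr}{Z^{\mathrm{red}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\title{Multi-point distance statistics\\ of maps coupled to matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider maps with colored edges, in which each face is weighted according to the colors around it. This class contains Boltzmann maps and the Ising model. We count rooted maps of any fixed genus with any number of marked vertices at prescribed pairwise graph distances, and we prove that the generating function is a universal rational function of finitely many boundary amplitudes of the model. The denominators are Hankel determinants indexed by words. On the sphere only disk amplitudes occur, and the two-point function has a closed determinantal form. It follows that all multi-point functions of planar maps without matter are Laurent polynomials in the two-point data, and that those of the Ising model with bounded face degrees are algebraic. We also work out a four-point function explicitly.
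\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context and motivation}

Much of our exact knowledge of the geometry of random maps comes from counting maps with marked points at prescribed graph distances. With two points, this count is the \emph{distance-dependent two-point function}. Its scaling form was predicted in \cite{AW95}. Its discrete form was found in \cite{BDG03} for bipartite planar maps, and in \cite{BG12} for arbitrary face weights, where it is expressed through Hankel determinants of the generating functions of maps with a boundary. Recently, Bouttier, Guitter and Manet \cite{BGM26} obtained the two-point function of block-weighted quadrangulations, by cutting along $2$-cycles and inverting the resulting relation between series. The three-point function has been computed for quadrangulations \cite{BG08} and for general and bipartite maps counted by edges and faces \cite{FG14}. Some distance statistics of quadrangulations are also known in genus one \cite{Gui10}.

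Two obstacles have limited this program. The first is the \emph{number of points}. The bijection behind the three-point function \cite{Mie09} keeps track of a single function on the vertices, namely the minimum of the distances to $n$ sources, shifted by $n$ delays. For $n=3$ the delays can be tuned to the three distances. For $n\geq4$ there are more distances than delays, and the geodesics joining different pairs of points may cross.

The second obstacle is \emph{matter}. When the map carries a statistical model such as the Ising model, matrix integrals still count the maps with a boundary. However, the known encodings by trees control a modified distance, for which some edges are blocked \cite{BDG07}. Borot \cite[Section V.1.4]{Bor11} raised the question of extending the method of \cite{BG12} to decorated maps. To our knowledge, no general exact solution for the graph distance was available in either situation.

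\bigskip

In this paper we remove both obstacles at the level of generating functions. We treat any number of points, any genus, and any matter with finitely many colors. We show that the generating function with all distances prescribed is obtained from the ordinary boundary amplitudes, which contain no reference to distances, by finitely many additions, multiplications and divisions by Hankel determinants. The recipe does not depend on the face weights.

The method is to prescribe more than what is asked, namely the \emph{whole} matrix of distances between the corners of the boundary. If the boundary has a shortcut, we cut along it and obtain simpler maps. Only one distance matrix has no shortcut, and its generating function is found by subtraction. The difficulty is that a shortcut is not unique, and that the condition which singles out the leftmost one cannot be read from distances. We show that this condition is implemented by inverting a finite matrix, which is block-triangular with explicit diagonal blocks.

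Cutting along leftmost geodesics is the basis of the slice decomposition \cite{BG12}; see also \cite{LG13,BGM22}. The composition of boundary distance matrices by min-plus products is classical in the algorithmic literature, see for instance \cite{Tis15}.

Our formulas are finite, but their size grows quickly with the distances, and we do not extract a continuum limit from them. In particular, we do not determine the Hausdorff dimension of maps coupled to critical matter.

\subsection{Basic definitions and notations}

A \emph{map} is a finite connected graph, with loops and multiple edges allowed, drawn on a closed oriented surface so that all faces are disks. It is considered up to orientation-preserving homeomorphisms. The graph distance is denoted $\dist$, and a \emph{geodesic} is a shortest path.

We fix $N\geq1$ and give each edge a \emph{color} in $\{1,\dots,N\}$. Some faces may be declared to be \emph{boundaries}, and the others are \emph{inner faces}. Boundaries need not be simple or disjoint. We follow the contour of an inner face with this face on the left, and that of a boundary with the boundary face on the right. For each nonempty cyclic word $w$ in the colors, we take a formal variable $g_w$. The \emph{weight} of a map is the product over its inner faces of the variables $g_w$, where $w$ is read along the contour. For $N=1$ we get Boltzmann maps, with a weight $g_k$ per face of degree $k$. For general $N$ we get the Feynman expansion of an arbitrary single-trace model of $N$ matrices.

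The \emph{amplitude} $\tau_\fg(w_1,\dots,w_k)$ is the total weight of the maps of genus $\fg$ with $k$ numbered and rooted boundaries, along which one reads the words $w_1,\dots,w_k$. We write $\tau(w):=\tau_0(w)$ for the \emph{disk amplitudes}, with $\tau(\emptyset)=1$. With $\bar u$ denoting the reverse of the word $u$, the \emph{Hankel determinants} are
\begin{equation}
\Delta_j:=\det\big(\tau(\bar u v)\big)_{|u|,|v|\leq j}\quad(j\geq0),\qquad \Delta_j:=1\quad(j<0).
\end{equation}
They have constant term $1$, as we shall see in Lemma~\ref{lem:hankel}. We introduce the two rings of formal power series
\begin{equation}
\cA_0:=\Z\big[\tau(w),\,\Delta_j^{-1}\big]\ \subset\ \cA:=\Z\big[\tau_\fg(w_1,\dots,w_k),\,\Delta_j^{-1}\big].
\end{equation}
An element of $\cA$ is a polynomial with integer coefficients in finitely many amplitudes, divided by a product of Hankel determinants. Since the $g_w$ are independent variables, such an expression holds for all face weights at once.

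Finally, let $\bd=(d_{ij})_{1\leq i<j\leq n}$ be positive integers. The planar \emph{$n$-point function} $G(\bd)$ is the total weight of the planar maps without boundary having $n$ marked vertices $v_1,\dots,v_n$ such that $\dist(v_i,v_j)=d_{ij}$. For $n=2$ we write $G(d)$, and we divide the weight of each map by its number of automorphisms. For $n\geq3$ there are no nontrivial automorphisms.

\subsection{Outline of this paper}

Section~\ref{sec:boundary} contains the main result, Theorem~\ref{thm:main}, on maps with a prescribed boundary metric. Its consequence for rooted maps of any genus is Corollary~\ref{cor:rooted}. We describe the cutting operation in Section~\ref{ssec:cut}, study the matrix to be inverted in Section~\ref{ssec:digons}, and carry out the induction in Section~\ref{ssec:induction}.

Section~\ref{sec:sphere} deals with the unrooted planar $n$-point functions. Theorem~\ref{thm:two} gives the two-point function in closed form, and Theorem~\ref{thm:n} covers all $n\geq3$.

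Section~\ref{sec:appli} is devoted to applications: maps without matter, an explicit four-point function, the Ising model, and large quadrangulations. Section~\ref{sec:conc} gathers some checks and open questions.

\section{Maps with a prescribed boundary metric}
\label{sec:boundary}

\subsection{Patches and their types}

A \emph{patch} is a finite disjoint union of maps, each having at least one boundary, with all boundaries of positive length. We call \emph{posts} the corners of the boundaries. Posts carry distinct names, so a patch has no nontrivial automorphism. A patch may also have \emph{marks}, which are distinct vertices with distinct names. A mark may lie on a boundary. A \emph{side} is a portion of the contour of a boundary, going from a post to a post.

The \emph{shape} of a patch consists of the cyclic lists of posts along the boundaries, the distribution of boundaries and marks among the connected components, and the genera of the components. A \emph{disk} is a connected patch of genus $0$ with one boundary.

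We fix an integer $K\geq1$. The \emph{type} of a patch consists of its shape, the colors along its boundaries, and the numbers
\[
\min\big(K,\dist(x,y)\big),\qquad x,y\text{ posts or marks}.
\]
There are finitely many types of each shape. A type is \emph{tame} if every mark is at distance less than $K$ from some post. We denote by $Z(\theta)$ the total weight of the patches of type $\theta$.

\begin{thm}\label{thm:main}
For every tame type $\theta$, the series $Z(\theta)$ belongs to $\cA$. If $\theta$ is the type of a disk, then $Z(\theta)$ belongs to $\cA_0$. In both cases, an expression for $Z(\theta)$ is produced by the finite recursion of Section~\ref{ssec:induction}, and its denominator only involves the $\Delta_j$ with $j<K$.
\end{thm}

\begin{cor}\label{cor:rooted}
Consider the maps of genus $\fg$ without boundary, rooted at an oriented edge, with $n$ distinct marked vertices whose mutual distances and distances to the root vertex are all prescribed. Their total weight belongs to $\cA$, and to $\cA_0$ if $\fg=0$.
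\end{cor}

\begin{proof}
Open the root edge into a boundary of length $2$. This gives bijectively all connected patches with one boundary of length $2$ whose two colors agree, except those reduced to a single edge, which have weight $1$. Take $K$ larger than all the prescribed distances and sum over the relevant types.
\end{proof}

The rest of this section is the proof of Theorem~\ref{thm:main}.

\subsection{Cutting along a leftmost path}
\label{ssec:cut}

A \emph{target} $T$ in a patch is either a nonempty list of posts or a single mark. The \emph{level} of a vertex is its distance to $T$. A path is \emph{descending} if the level drops by one at each step and if it ends at level $0$.

Let $P$ be a connected patch with a target $T$, and let $A\notin T$ be a post at level $d$. If $T$ is a mark, we assume $d\geq1$. The \emph{leftmost descending path} $\gamma$ from $A$ is built as follows. At each vertex of positive level, we turn clockwise from the edge of arrival (from the corner $A$ at the first step) and take the first edge that leads one level down. Let $z$ be the last vertex of $\gamma$.

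To \emph{cut} $P$ along $\gamma$, we first make a slit. We double the edges of $\gamma$ and all its vertices except $z$, and we let the boundary through $A$ run into the slit. This boundary gains two sides of length $d$. The \emph{left bank} goes from a copy of $A$ to $z$, and the \emph{right bank} comes back to the other copy of $A$. They are separated by a new corner at $z$, called the \emph{tip}. If $d=0$, the tip is $A$ itself. We then distinguish two cases.
\begin{itemize}
\item If $T$ is a mark, we forget this mark, and the new target $T'$ is the tip.
\item If $T$ is a list of posts, let $B$ be the first of them located at $z$. We split $z$ into two vertices along a line from the tip to $B$. This turns these two corners into two new posts, at the ends of the two banks. We obtain $T'$ from $T$ by replacing $B$ with these two posts. Topologically, we have cut the bordered surface along an arc from $A$ to $B$.
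\end{itemize}
The remaining marks on $\gamma$ are put on the right bank. We call $P'$ the resulting patch, which has one or two components.

Let $\beta$ be a side ending at a post of the target. We say that $\beta$ is \emph{admissible} if it is a descending path and carries no mark. When $\beta$ has length less than $K$, this is a property of the type. We say that $\beta$ is \emph{strict} if, in addition, it is the only descending path from its first vertex. Strictness is \emph{not} a property of the type. We denote by $\Zs(\theta;\beta,T)$ the total weight of the patches of type $\theta$ in which $\beta$ is strict.

\begin{lem}\label{lem:cut}
Let $\theta$ be a connected tame type, with $A$ and $T$ as above and $d<K$. There is a finite set $\Theta$ of tame types such that cutting is a weight-preserving bijection from the patches of type $\theta$ onto the patches whose type is in $\Theta$ and whose left bank is strict. Hence
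\begin{equation}\label{eq:cut}
Z(\theta)=\sum_{\theta'\in\Theta}\Zs(\theta';\text{left bank},T').
\end{equation}
\end{lem}

\begin{proof}
Give each vertex of $P'$ the level that it had in $P$. This function changes by at most one along each edge, and it vanishes exactly at the vertices of $T'$. Every other vertex has a neighbor one level down; for a copy of a vertex of $\gamma$, this neighbor is found along its bank. So this function is the distance to $T'$, and both banks, oriented like $\gamma$, are descending. By the choice of $\gamma$, the only edge going down from a vertex of the left bank is the next edge of that bank. Thus the left bank is strict.

Conversely, let $P'$ be a patch with one of the finitely many shapes that cutting can produce. Consider the following conditions.
\begin{enumerate}
\item[(a)] The two banks are descending for $T'$ and carry the same colors. They have no common vertex, apart from the tip when $T$ is a mark. The left bank carries no mark.
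\item[(b)] Sewing the two banks together gives a patch of type $\theta$ in which, if $T$ is a list of posts, $B$ is the first post of $T$ at the end of the seam.
\end{enumerate}
Under (a), the banks are simple paths that can indeed be sewn. Identified vertices have equal levels, so sewing preserves the levels. The seam is therefore a descending path, and it is the leftmost one if and only if the left bank is strict. It follows that the image of the cutting map consists of the patches that satisfy (a) and (b) and have a strict left bank, and that sewing is its inverse.

It remains to see that (a) and (b) depend only on the type of $P'$. For (a), this holds because $d<K$. For (b), note that a path in the sewn patch is a concatenation of paths of $P'$ joined at vertices of the banks, and that these vertices carry posts. So the new distances between posts and marks are minima of sums of old ones, and this operation is compatible with truncation at $K$.

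Finally, a shortest path from a mark to a post of $P$ either survives the cut or meets a bank earlier. Hence $P'$ is tame.
\end{proof}

\begin{rem}\label{rem:disk}
Suppose that $P$ is a disk without marks and that $T$ is a single post $B$. Then $P'$ consists of two disks. Summing over all types, we get a bijection onto the pairs formed by a left disk, in which the seam is the only geodesic between its ends, and a right disk, in which the seam is a geodesic. The mirror statement holds for the rightmost geodesic.
\end{rem}

\subsection{Geodesic digons}
\label{ssec:digons}

A \emph{digon} of length $d$ is a disk of perimeter $2d$ with two opposite posts at distance $d$. These are its \emph{poles}, called bottom and top. Its left and right sides are both geodesics. For words $u,v$ of length $d$, let $h_d(u,v)$ be the total weight of the unmarked digons with colors $u$ on the left side and $v$ on the right side, both read upwards. We view $h_d$ as a square matrix of size $N^d$, and we set $h_0=1$.

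\begin{lem}\label{lem:hankel}
We have $\det h_d=\Delta_d/\Delta_{d-1}$, and this series has constant term $1$. In particular it is invertible in $\cA_0$.
\end{lem}

\begin{proof}
A disk counted by $\tau(\bar uv)$ has two distinguished posts, joined on the left by a side with colors $u$ and on the right by a side with colors $v$. Cut it along the leftmost geodesic between these posts, and then cut the right piece along the rightmost one. By Remark~\ref{rem:disk},
\[
\tau(\bar uv)=\sum_{d\geq 0}\ \sum_{|u'|=|v'|=d}\Lambda(u,u')\,h_d(u',v')\,\Lambda'(v',v).
\]
Here $\Lambda(u,u')$ counts the disks with left side $u$ whose right side, with colors $u'$, is the only geodesic between its ends, and $\Lambda'$ is defined symmetrically. We set $\Lambda(\emptyset,\emptyset)=\Lambda'(\emptyset,\emptyset)=1$.

Clearly $\Lambda(u,u')=0$ if $|u'|>|u|$. If $|u'|=|u|$, the two sides must coincide, so $\Lambda(u,u')=\delta_{u,u'}$. Thus $\Lambda$ and $\Lambda'$ are unitriangular, and $\Delta_j=\prod_{d\leq j}\det h_d$. A digon without inner faces is a path, so the constant term of $h_d$ is the identity matrix.
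\end{proof}

We now study the effect of sewing a digon onto a side. Fix a shape and a side $\beta$ of length $d$, with $1\leq d<K$ and posts $\beta_0,\dots,\beta_d$. Let $\Phi$ be any set of arrays of truncated distances, each coming from a patch of this shape in which $\beta$ is a geodesic. If we sew the left side of an unmarked digon $D$ onto $\beta$, and call $\beta$ its right side, we get a patch of the same shape. Its array, denoted $\varphi\circ D$, depends only on the old array $\varphi$ and on the type of $D$.

Let $M$ be the square matrix indexed by the pairs $(\varphi,u)$, with $\varphi\in\Phi$ and $|u|=d$, whose entry $M\big((\varphi,u),(\varphi',v)\big)$ is the total weight of the digons $D$ with colors $u,v$ such that $\varphi\circ D=\varphi'$.

\begin{lem}\label{lem:inverse}
The determinant of $M$ is a product of factors $\det h_i$ with $i\leq d$.
\end{lem}

\begin{proof}
The seam is a geodesic in both pieces. An excursion of a path into one piece can therefore be replaced by a portion of the seam, and both pieces are isometrically embedded in their union. The only entries of the array that can change are thus the functions
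\[
f(i)=\min\big(K,\dist(\beta_i,x)\big),\qquad 0\leq i\leq d,
\]
where $x$ is a mark or a post not interior to $\beta$. Let $D(i,k)$ be the distance in $D$ from the $i$-th vertex of the right side to the $k$-th vertex of the left side. Then $f$ is changed into
\[
f'(i)=\min\Big(K,\ \min_k\big(D(i,k)+f(k)\big)\Big).
\]
Both $f$ and $f'$ are $1$-Lipschitz. Comparing distances to the bottom pole gives $D(i,k)\geq|i-k|$, so $f'\geq f$. Hence $M$ is block-triangular, with one diagonal block for each $\varphi\in\Phi$.

Call $i$ a \emph{valley} of $f$ if $f(i)<K$ and $f$ takes no smaller value at $i-1$ or $i+1$. We claim that $f'=f$ if and only if $D(i,i)=0$ at every valley $i$.

Suppose that $f'(i)=f(i)$ at a valley. The minimizing index $k$ then satisfies $f(k)\leq f(i)-|i-k|$. If $k\neq i$, the Lipschitz property forces $f$ to decrease at the first step from $i$ towards $k$, which is excluded. So $k=i$ and $D(i,i)=0$. Conversely, suppose that $D(i,i)=0$ at every valley. Then $f'=f$ at the valleys, and also wherever $f=K$. Any other index $i$ has a neighbor $j$ with $f(j)=f(i)-1$. By induction on $f(i)$, we get $f'(i)\leq f'(j)+1=f(i)$. This proves the claim.

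The diagonal block of $\varphi$ therefore counts the digons whose two sides touch at all heights in a certain set, namely the set of valleys of all the functions $f$. Such a digon is a chain of arbitrary digons, whose lengths are the gaps of this set in $\{0,\dots,d\}$. So the block is a Kronecker product of matrices $h_i$, and the lemma follows.
\end{proof}

\subsection{The recursion}
\label{ssec:induction}

To a connected shape of genus $\fg$, with $k$ boundaries of total length $p$ and with $n$ marks, we assign the \emph{rank}
\[
(c,p),\qquad c:=2\fg+k-1+n.
\]
Ranks are ordered lexicographically. We have $c=0$ exactly for the disks without marks.

Cutting towards a mark lowers $c$ by one. Cutting along an arc between two posts raises the Euler characteristic of the bordered surface by one. So either the result is connected and $c$ drops by one, or the two posts were on the same boundary and we get two components with $c_1+c_2=c$.

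For a disconnected type, $Z$ is a product over the components. The same holds for $\Zs$, where the condition of strictness bears only on the component containing the side. We prove the following two statements for each rank, by induction on the rank.
\begin{itemize}
\item[(A)] $Z(\theta)\in\cA$ for every connected tame type $\theta$ of this rank.
\item[(B)] $\Zs(\theta;\beta,T)\in\cA$ for every such type, every list of posts $T$, and every admissible side $\beta$ of length less than $K$.
\end{itemize}
Assume that both statements hold for all ranks smaller than $(c,p)$.

\paragraph{Proof of (A).}
Suppose first that $\theta$ has a mark $v$. By tameness, some post $A$ is at distance $d<K$ from $v$. If $d=0$, the mark can be forgotten without changing $Z(\theta)$. Otherwise, we apply \eqref{eq:cut} with target $v$. In both cases $c$ decreases, and we conclude by induction.

Suppose now that there is no mark. A \emph{shortcut} is a pair of distinct posts $A,B$ whose distance $d$ is less than $K$, and less than their distance along the boundary. The latter is taken to be infinite if they lie on different boundaries. If $\theta$ has a shortcut, we apply \eqref{eq:cut} with target $B$. A connected result has a smaller $c$. In a disconnected result, each component has $c_i\leq c$, and it has perimeter less than $p$ because both boundary arcs between $A$ and $B$ are longer than $d$. Again we conclude by induction.

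For a given shape and given boundary colors $w_1,\dots,w_k$, at most one type $\theta_0$ has no shortcut, since all its truncated distances are then those measured along the boundary. We obtain it by subtraction:
\begin{equation}\label{eq:subtract}
Z(\theta_0)=\tau_\fg(w_1,\dots,w_k)-\sum_{\theta\neq\theta_0}Z(\theta),
\end{equation}
where the sum runs over the other types with the same shape and colors. This proves (A) at rank $(c,p)$.

\paragraph{Proof of (B).}
Let $A$ be the first post of $\beta$, and let $d$ be the length of $\beta$. If $d=0$, then $\Zs=Z$ and there is nothing to prove. Otherwise, reorder $T$ so that the end of $\beta$ comes first; this does not affect $\Zs$. We apply \eqref{eq:cut} to $Z(\theta)$ with the post $A$ and the target $T$, and we examine the terms on the right-hand side.

A connected term has a smaller $c$, so it belongs to $\cA$. In a disconnected term, the cut goes from $A$ to a post $B\in T$ on the same boundary. This boundary is divided into two arcs, and the one that starts with $\beta$ lies to the right of the cut. Both arcs have length at least $d$, because they join $A$ to $T$. So both components have $c_i\leq c$ and perimeter at most $p$. The right component carries no condition of strictness, and it contributes a factor in $\cA$ by (A).

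The left component has a smaller rank, unless the right component has $c_2=0$ and the right arc has length exactly $d$. In this last case the right arc is $\beta$ itself, and the right component is an unmarked digon. The left component then has the same shape as $\theta$, with the left bank in the role of $\beta$ and with the same target.

Let $\Phi$ be the set of arrays of the tame types of this shape in which $\beta$ is admissible. Keep the colors outside $\beta$ fixed, so that a type is specified by a pair $(\varphi,u)$. We have shown that
\begin{equation}\label{eq:system}
\sum_{\varphi\in\Phi,\ |u|=d}\Zs(\varphi,u)\,M\big((\varphi,u),(\varphi',v)\big)
= Z(\varphi',v)-\big(\text{terms of smaller rank}\big)
\end{equation}
for all $\varphi'\in\Phi$ and $|v|=d$, where the right-hand side belongs to $\cA$.

The entries of $M$ are sums of series $Z(\delta)$ over types $\delta$ of digons. These have rank $(0,2d)$, which is at most $(c,p)$, so the entries of $M$ belong to $\cA$ by (A). By Lemmas~\ref{lem:hankel} and~\ref{lem:inverse}, the determinant of $M$ is invertible in $\cA_0$. Cramer's rule gives (B).

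\medskip

Cutting a disk only produces disks. So, if we start from a disk, only disk amplitudes appear in \eqref{eq:subtract}. The only divisions are by the $\det h_i$ with $i<K$. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Marked vertices on the sphere}
\label{sec:sphere}

We turn to the planar $n$-point functions $G(\bd)$, for which no root is available to launch a leftmost path. The results are as follows.

\begin{thm}\label{thm:two}
For any number $N$ of colors and any $d\geq1$, the two-point function is
\begin{equation}\label{eq:two}
G(d)=\log\frac{\Delta_d}{\Delta_{d-1}}-2N\log\frac{\Delta_{d-1}}{\Delta_{d-2}}+N^2\log\frac{\Delta_{d-2}}{\Delta_{d-3}}.
\end{equation}
\end{thm}

\begin{thm}\label{thm:n}
For any $n\geq3$ and any $\bd$, the $n$-point function $G(\bd)$ belongs to $\cA_0$.
\end{thm}

\subsection{Choosing a geodesic}

In this subsection, we consider a digon, or a planar map with two distinguished vertices that we also call its bottom and top poles. Geodesics always go from the bottom to the top. A \emph{puncture} is an inner face, or a vertex lying on no geodesic.

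In a digon, each geodesic leaves the puncture either on its left or on its right. A punctured digon is \emph{reduced} if its right side is the only geodesic having the puncture on its left.

\begin{lem}\label{lem:reduced}
Punctured digons of length $d$ are in weight-preserving bijection with the pairs formed by a reduced digon and a digon, both of length $d$, with matching colors. The second is sewn to the right of the first.
\end{lem}

\begin{proof}
Two geodesics can only meet at vertices that are at the same height on both. Their left envelope is therefore a geodesic, and the region to its left is the intersection of the regions to their left. So there is a leftmost geodesic among those having the puncture on their left. Cutting along it gives the desired pair.

Conversely, sewing such a pair preserves the distances to the poles, and gives a punctured digon. Consider any geodesic having the puncture on its left. Its left envelope with the seam lies in the reduced digon, so it equals the seam. Thus the seam is the leftmost such geodesic.
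\end{proof}

\begin{lem}\label{lem:close}
Let $d\geq1$. Consider the reduced digons of length $d$ whose two sides carry the same colors and meet only at the poles. Sewing the two sides together is a bijection from these digons onto the punctured planar maps with two poles at distance $d$.
\end{lem}

\begin{proof}
Cutting a planar map along a geodesic $\gamma$, without splitting the poles, gives a digon whose sides have the same colors and meet only at the poles. This operation preserves the distances to both poles, and sewing is its inverse. So we must show that exactly one choice of $\gamma$ gives a reduced digon.

Let $H$ be the union of all geodesics, oriented upwards, and let $F$ be the face of $H$ containing the puncture. The height changes by $\pm1$ at each step along the contour of $F$. Hence some edge $e$ of $H$ has $F$ on its left, and we fix such an edge.

We extend $e$ into a geodesic $\gamma_0$ as follows. Going up, we always take the first outgoing edge of $H$ met when turning clockwise from the current edge. Going down, we always take the first incoming edge of $H$ met when turning counterclockwise from the current edge. In other words, a geodesic $\gamma$ through $e$ equals $\gamma_0$ if and only if no edge of $H$ leaves $\gamma$ on its left above $e$, and no edge of $H$ enters $\gamma$ on its left below $e$.

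Cut along an arbitrary geodesic $\gamma$. The right side of the digon is the copy of $\gamma$ that keeps the edges attached to $\gamma$ on its left. Let $\tilde e$ be the copy of $e$ that has $F$ on its left. It lies on some geodesic of the digon, and every geodesic through $\tilde e$ has the puncture on its left.

If the digon is reduced, the right side is thus the only geodesic through $\tilde e$. Then $e$ belongs to $\gamma$, and the characterization above gives $\gamma=\gamma_0$.

Conversely, let $\gamma=\gamma_0$. Then $\tilde e$ lies on the right side, and a geodesic avoiding $\tilde e$ has $F$ on its right. So a geodesic having the puncture on its left passes through $\tilde e$. By the characterization above, it must then follow the right side in both directions. The digon is reduced.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:two}}

Let $\mathcal D:=\sum_w g_w\,\partial/\partial g_w$, an operator which marks an inner face. We take this face as the puncture. By Lemma~\ref{lem:reduced}, the matrix $(\mathcal Dh_d)\,h_d^{-1}$ counts the reduced digons according to the colors of their two sides. Hence
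\[
\mathcal D\log\det h_d=\Tr\big((\mathcal Dh_d)\,h_d^{-1}\big)
\]
counts the reduced digons whose two sides carry the same colors.

The common vertices of the two sides divide a digon into pieces. Each piece is either a single edge or is bounded by a simple cycle. In a reduced digon, only the piece containing the puncture is of the second kind, since we could otherwise reroute the right side through the left arc of another piece. A reduced digon is therefore a reduced digon with a simple boundary, extended by a path of length $i\geq0$ at the bottom and a path of length $j\geq0$ at the top. Conversely, any such extension is reduced.

The two paths can be colored in $N^{i+j}$ ways. A planar map with two marked vertices and a marked face has no nontrivial automorphism, so Lemma~\ref{lem:close} yields
\[
\mathcal D\log\det h_d=\sum_{i+j<d}N^{i+j}\,\mathcal DG(d-i-j).
\]
Neither $\log\det h_d$ nor the two-point function has a constant term, so we may remove $\mathcal D$:
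\begin{equation}\label{eq:logdet}
\log\det h_d=\sum_{m=1}^{d}(d-m+1)\,N^{d-m}\,G(m).
\end{equation}
This is a convolution with the coefficients of $(1-Nt)^{-2}$. Inverting it and using Lemma~\ref{lem:hankel} gives \eqref{eq:two}.\qed

\subsection{Proof of Theorem~\ref{thm:n}}

Renumber the points so that $d:=d_{12}$ is the smallest of the distances. Then none of $v_3,\dots,v_n$ lies on a geodesic from $v_1$ to $v_2$. We take $v_1,v_2$ as poles and $v_3$ as the puncture, and we choose $K>\max d_{ij}$.

We consider the digons of length $d$ that carry some of the marks $v_3,\dots,v_n$, each of them lying on no geodesic and at distance less than $K$ from the bottom pole. These conditions can be read from the type, and they imply tameness. They hold for two digons sewn side by side if and only if they hold for both, because sewing preserves the distances to the poles.

For such a type $\theta$ containing $v_3$, let $\Zr(\theta)$ be the total weight of the reduced digons of type $\theta$. Lemma~\ref{lem:reduced} gives
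\[
Z(\theta)=\sum_{\theta',\delta}\Zr(\theta')\,Z(\delta),
\]
where the sum runs over the pairs of types that yield $\theta$ when sewn, with $v_3$ in $\theta'$. By Theorem~\ref{thm:main}, all the series $Z$ here belong to $\cA_0$. In the terms where $\delta$ has a mark, $\theta'$ has fewer marks than $\theta$. The remaining terms form a linear system whose matrix is of the kind treated in Lemma~\ref{lem:inverse}, with $\beta$ the right side. By induction on the number of marks, $\Zr(\theta)$ belongs to $\cA_0$.

Finally, by Lemma~\ref{lem:close}, $G(\bd)$ is the sum of $\Zr(\theta)$ over the types $\theta$ such that the two sides carry the same colors, meet only at the poles, and give the distances $\bd$ once sewn together. As in the proof of Lemma~\ref{lem:cut}, these are conditions on the type.\qed

\section{Applications}
\label{sec:appli}

\subsection{Maps without matter}

Let $N=1$, and write $\tau_k$ for the disk amplitude with perimeter $k$. Expand
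\begin{equation}\label{eq:Jfrac}
\sum_{k\geq0}\tau_kz^k=\cfrac{1}{1-S_0z-\cfrac{R_1z^2}{1-S_1z-\cfrac{R_2z^2}{1-\cdots}}}.
\end{equation}
Each $\tau_k$ is a polynomial with integer coefficients in the $R_i$ and $S_i$, and we have $h_d=R_1\cdots R_d$. It is shown in \cite{BG12} that $R_i$ and $S_i^2$ are the cumulative two-point functions of rooted planar maps. Our results therefore say that the two-point data determine all the other distance statistics by finite formulas.

\begin{cor}\label{cor:laurent}
For $N=1$, every planar $n$-point function with $n\geq3$, and every series $Z(\theta)$ with $\theta$ the tame type of a disk, belongs to
\[
\Z\big[S_0,S_1,\dots,R_1^{\pm1},R_2^{\pm1},\dots\big].
\]
If the face degrees are bounded, then these series are algebraic, and so are those of Corollary~\ref{cor:rooted} in every genus.
\end{cor}

\begin{proof}
The first statement follows from Theorems~\ref{thm:main} and~\ref{thm:n}, since each $\Delta_j$ is a monomial in the $R_i$. For the second, we use the classical fact that all amplitudes $\tau_\fg$ are algebraic when only finitely many face weights are nonzero \cite[Chapter~3]{Eyn16}.
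\end{proof}

\subsection{A four-point function}
\label{ssec:four}

We illustrate the recursion on a case where two crossing distances are constrained together. We consider bipartite maps, for which $S_i=0$, and we set $r_i:=R_i-R_{i-1}$ for $i\geq2$.

\begin{prop}\label{prop:four}
For arbitrary weights on faces of even degree, the four-point function with $d_{12}=d_{23}=d_{34}=d_{14}=2$ and $d_{13}=d_{24}=4$ is
\begin{equation}\label{eq:four}
G(\bd)=\frac{\big(R_1R_3\,r_4-2R_1\,r_2r_3+r_2^3\big)^2}{R_1^4R_2^2}.
\end{equation}
\end{prop}

\begin{proof}
Let $O$ count the disks with posts $0,\dots,7$ such that $\dist(0,4)=\dist(2,6)=4$. The first condition alone gives $h_4$. We must remove the disks with $\dist(2,6)=0$, which have total weight $h_2^2$, and those with $\dist(2,6)=2$.

Cut a disk of the latter kind along the leftmost geodesic from $2$ to $6$. We get two hexagons, each made of three geodesic sides of length $2$. Call a hexagon \emph{flat} if the middle of the seam is adjacent to the opposite post. The condition $\dist(0,4)=4$ holds if and only if the two hexagons are not both flat.

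Let $t$ be the total weight of these hexagons, and $t_1$ that of the flat ones. A side of length $2$ fails to be a geodesic exactly when its ends coincide, in which case it encloses a disk of weight $\tau_2=R_1$. Inclusion--exclusion and \eqref{eq:Jfrac} give
\[
t=\tau_6-3R_1\tau_4+2R_1^3=h_2\,(R_3+r_2).
\]
A flat hexagon consists of two digons of length $2$ sewn along an edge, which is strict in one of them. So $t_1=h_2^2/h_1=R_1R_2^2$.

The hexagons with a strict seam have total weight $t/h_2$. The flat ones among them have weight $t_1/h_1^2$, because sewing a digon preserves flatness only if its two sides touch in the middle. Therefore
\begin{equation}\label{eq:O}
O=h_4-h_2^2-\frac{t^2}{h_2}+\frac{t_1^2}{h_1^2}=R_2\big(R_1R_3\,r_4-2R_1\,r_2r_3+r_2^3\big).
\end{equation}

Now take a map counted by $G(\bd)$. Any four geodesics $v_1v_2$, $v_2v_3$, $v_3v_4$, $v_4v_1$ form a simple closed curve. Indeed, two consecutive ones concatenate into a geodesic, and if two opposite ones met we would have $d_{13}+d_{24}\leq4$. So each of these four pairs of points has a leftmost and a rightmost geodesic, which enclose a digon.

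Removing the four digons leaves two octagons, of the kind counted by $O$, in which all four sides are strict. Such octagons have total weight $O/h_2^4$, since the digons on the four sides can be detached independently. Conversely, any gluing of such pieces has the required distances, because the distances to $v_1$, and those to $v_2$, agree along all the seams. Hence $G(\bd)=(O/h_2^4)^2\,h_2^4$, which is \eqref{eq:four}.
\end{proof}

For quadrangulations with a weight $g$ per face, we have $R_0=0$ and $R_i=1+gR_i(R_{i-1}+R_i+R_{i+1})$ for $i\geq1$ \cite{BDG03}. Equation~\eqref{eq:four} then gives
\[
G(\bd)=g^8+56\,g^9+1834\,g^{10}+\cdots.
\]
The first term corresponds to two $2\times2$ square grids glued along their boundaries.

\subsection{The Ising model}

Put a spin $\sigma=\pm1$ on each face, a weight $g_k$ on each face of degree $k$, and a weight $1+\kappa^2\sigma\sigma'$ on each edge between the spins $\sigma$ and $\sigma'$. This is the Ising model, with $\kappa^2$ the hyperbolic tangent of the coupling. Expanding the edge weights shows that it is the model with $N=2$ colors and
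\[
g_w=g_{|w|}\sum_{\sigma=\pm1}(\sigma\kappa)^{|w|_2},
\]
where $|w|_2$ is the number of letters $2$ in $w$. The underlying maps, and hence their distances, are unchanged.

\begin{cor}\label{cor:ising}
For the Ising model on planar maps with bounded face degrees, the series $\exp G(d)$ and all the $n$-point functions with $n\geq3$ are algebraic functions of $\kappa$ and the $g_k$.
\end{cor}

\begin{proof}
By Theorems~\ref{thm:two} and~\ref{thm:n}, it suffices to know that all disk amplitudes are algebraic. This is classical, and we recall the argument \cite{Sta93}. View $\tau$ as a linear form on noncommutative polynomials in $X_1,X_2$, and set $Y_\pm:=X_1\pm\kappa X_2$. The series $\tau(Y_+^k)$ are the amplitudes with monochromatic boundary condition, and they are algebraic \cite{BK87}, \cite[Chapter~8]{Eyn16}.

Remove the first boundary edge of a disk, and combine its two possible colors with coefficients $1$ and $\kappa^{-1}$. For any word $W$ in $Y_+,Y_-$, this gives
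\[
\frac{1+\kappa^{-2}}4\,\tau(Y_+W)+\frac{1-\kappa^{-2}}4\,\tau(Y_-W)=\sum_{W=W'Y_+W''}\tau(W')\,\tau(W'')+\sum_kg_k\,\tau(Y_+^{k-1}W).
\]
Since $\tau$ is cyclically invariant, an induction on the number of letters $Y_-$ expresses every disk amplitude as a polynomial in the $\tau(Y_+^k)$.
\end{proof}

For example, suppose that all faces have even degree, and write $\tau_w$ for $\tau(w)$. Then \eqref{eq:two} gives $\exp G(1)=\tau_{11}\tau_{22}$ and
\[
\exp G(2)=\frac{\big[(\tau_{1111}-\tau_{11}^2)(\tau_{2222}-\tau_{22}^2)-(\tau_{1122}-\tau_{11}\tau_{22})^2\big]\big[\tau_{1122}^2-\tau_{1212}^2\big]}{(\tau_{11}\tau_{22})^4}.
\]

\subsection{Asymptotic enumeration}

Since only finitely many amplitudes enter a multi-point function, their singular behavior is passed on to it. We spell this out for quadrangulations.

\begin{prop}\label{prop:asym}
Let $n\geq3$. For planar quadrangulations, $G(\bd)$ is a rational function of $\sqrt{1-12g}$ with rational coefficients, and there is a rational number $c_\bd$ such that
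\begin{equation}\label{eq:asym}
[g^m]\,G(\bd)=\big(c_\bd+o(1)\big)\,\frac{12^m}{\sqrt\pi\,m^{5/2}},\qquad m\to\infty.
\end{equation}
If $v_1$ is a uniform vertex of a uniform rooted quadrangulation with $m$ faces, the mean number of tuples $(v_2,\dots,v_n)$ realizing the distances $\bd$ tends to $2c_\bd$.
\end{prop}

\begin{proof}
Let $\epsilon:=\sqrt{1-12g}$ and $R:=2/(1+\epsilon)$. The disk amplitudes are given by Tutte's formula, see for instance \cite{BG09}:
\[
\tau_{2k}=\frac{(2k)!}{k!\,(k+2)!}\,R^k\,(2k+2-kR)=\frac{2^{k+1}(2k)!}{k!\,(k+2)!}\cdot\frac{1+(k+1)\epsilon}{(1+\epsilon)^{k+1}}.
\]
They are rational in $\epsilon$, and their expansions at $\epsilon=0$ have no linear term.

There are $Q_m\sim2\cdot12^m/(\sqrt\pi\,m^{5/2})$ rooted quadrangulations with $m$ faces. So the coefficients of each two-point function are $O(12^mm^{-3/2})$, and \eqref{eq:logdet} shows that no $\Delta_j$ vanishes for $|g|\leq1/12$.

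By Theorem~\ref{thm:n}, $G(\bd)$ is thus rational in $\epsilon$, has no pole for $|g|\leq1/12$, and has no linear term at $\epsilon=0$. Singularity analysis \cite[Chapter~VI]{FS09} gives \eqref{eq:asym}, where $c_\bd$ is $3/4$ times the coefficient of $\epsilon^3$. Finally, the mean number of tuples equals $4m\,[g^m]G(\bd)/((m+2)Q_m)$.
\end{proof}

Let us return to Proposition~\ref{prop:four}. At $g=1/12$, the series $R_1,\dots,R_4$ equal $\frac43,\frac53,\frac95,\frac{28}{15}$. Their constants in the normalization \eqref{eq:asym} are $2,\frac{23}2,\frac{1809}{50},\frac{2158}{25}$. Differentiating \eqref{eq:four}, we find that the limiting mean number of triples $(v_2,v_3,v_4)$ is exactly $3.6021132$.

\section{Conclusion, discussion}
\label{sec:conc}

We close with some consistency checks, and with the questions that our results leave open.

\paragraph{The two-point function.}
For $N=1$, Equation~\eqref{eq:two} reads $G(1)=\log R_1$ and $G(d)=\log(R_d/R_{d-1})$ for $d\geq2$. This is the known two-point function of Boltzmann maps, with the $R_d$ given by the Hankel determinants of \cite{BG12}. Theorem~\ref{thm:two} is the extension of that result to decorated maps: powers of one matrix are replaced by words in several matrices.

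\paragraph{The size of the formulas.}
Continuing the computation of Section~\ref{ssec:four}, the bipartite disks of perimeter $8$ with no shortcut at all have total weight
\[
O-2R_1R_2\,r_3^2+r_2^4.
\]
For quadrangulations, the terms of order $g^3$, $g^4$ and $g^5$ cancel, and this series starts with $8g^6$. We recognize the eight rhombus tilings of a regular octagon. More generally, the smallest quadrangulated disks of perimeter $2k$ without shortcuts correspond to arrangements of $k$ pseudolines, see \cite{Cos20}. No closed formula is known for their number, which suggests that Theorem~\ref{thm:main} cannot be replaced in general by a product formula.

\paragraph{Block weights.}
The weight per block studied in \cite{BGM26} is not a product of face weights, so that model is not covered as it stands. We expect that the substitution along $2$-cycles used there can be combined with Theorem~\ref{thm:main}, applied to patches with several boundaries of length $2$. We have not carried this out.

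\paragraph{Large distances.}
The main open problem is to let the distances grow. For $N=1$ and $n=4$, this would give the joint law of the six distances between four uniform points of the Brownian sphere. For the critical Ising model, the distance exponent should be encoded in the decay of \eqref{eq:two}. This decay results from cancellations between determinants whose size is exponential in $d$, and we do not know how to analyze it.

\begin{thebibliography}{BGM26}

\bibitem[AW95]{AW95} J. Ambj\o rn and Y. Watabiki. Scaling in quantum gravity. \emph{Nuclear Phys. B} 445 (1995), 129--144.

\bibitem[BDG03]{BDG03} J. Bouttier, P. Di Francesco and E. Guitter. Geodesic distance in planar graphs. \emph{Nuclear Phys. B} 663 (2003), 535--567.

\bibitem[BDG07]{BDG07} J. Bouttier, P. Di Francesco and E. Guitter. Blocked edges on Eulerian maps and mobiles: application to spanning trees, hard particles and the Ising model. \emph{J. Phys. A} 40 (2007), 7411--7440.

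\bibitem[BG08]{BG08} J. Bouttier and E. Guitter. The three-point function of planar quadrangulations. \emph{J. Stat. Mech.} (2008), P07020.

\bibitem[BG09]{BG09} J. Bouttier and E. Guitter. Distance statistics in quadrangulations with a boundary, or with a self-avoiding loop. \emph{J. Phys. A} 42 (2009), 465208.

\bibitem[BG12]{BG12} J. Bouttier and E. Guitter. Planar maps and continued fractions. \emph{Comm. Math. Phys.} 309 (2012), 623--662.

\bibitem[BGM22]{BGM22} J. Bouttier, E. Guitter and G. Miermont. Bijective enumeration of planar bipartite maps with three tight boundaries, or how to slice pairs of pants. \emph{Ann. H. Lebesgue} 5 (2022), 1035--1110.

\bibitem[BGM26]{BGM26} J. Bouttier, E. Guitter and H. Manet. Distance statistics of block-weighted planar quadrangulations. arXiv:2609.06234 (2026).

\bibitem[BK87]{BK87} D. V. Boulatov and V. A. Kazakov. The Ising model on a random planar lattice: the structure of the phase transition and the exact critical exponents. \emph{Phys. Lett. B} 186 (1987), 379--384.

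\bibitem[Bor11]{Bor11} G. Borot. \emph{Quelques probl\`emes de g\'eom\'etrie \'enum\'erative, de matrices al\'eatoires, d'int\'egrabilit\'e, \'etudi\'es via la g\'eom\'etrie des surfaces de Riemann}. PhD thesis, arXiv:1110.1493 (2011).

\bibitem[Cos20]{Cos20} M. Cossarini. Discrete surfaces with length and area and minimal fillings of the circle. arXiv:2009.02415 (2020).

\bibitem[Eyn16]{Eyn16} B. Eynard. \emph{Counting Surfaces}. Birkh\"auser, 2016.

\bibitem[FG14]{FG14} \'E. Fusy and E. Guitter. The three-point function of general planar maps. \emph{J. Stat. Mech.} (2014), P09012.

\bibitem[FS09]{FS09} P. Flajolet and R. Sedgewick. \emph{Analytic Combinatorics}. Cambridge University Press, 2009.

\bibitem[Gui10]{Gui10} E. Guitter. Distance statistics in large toroidal maps. \emph{J. Stat. Mech.} (2010), P04018.

\bibitem[LG13]{LG13} J.-F. Le Gall. Uniqueness and universality of the Brownian map. \emph{Ann. Probab.} 41 (2013), 2880--2960.

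\bibitem[Mie09]{Mie09} G. Miermont. Tessellations of random maps of arbitrary genus. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42 (2009), 725--781.

\bibitem[Sta93]{Sta93} M. Staudacher. Combinatorial solution of the two-matrix model. \emph{Phys. Lett. B} 305 (1993), 332--338.

\bibitem[Tis15]{Tis15} A. Tiskin. Fast distance multiplication of unit-Monge matrices. \emph{Algorithmica} 71 (2015), 859--888.

\end{thebibliography}

\end{document}
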